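\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\uH}{u_{\rm H}}
\newcommand{\uM}{u_{\rm M}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Geometric control of the plate equation]{Geometric control of the plate equation with clamped, simply supported, and free edges}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
This paper concerns the Kirchhoff--Love plate equation in a smooth bounded domain. The question is whether the geometric control condition of Bardos, Lebeau, and Rauch implies observability when the plate operator is not the square of a Laplacian. High-frequency waves are split into a Helmholtz component and a modified Helmholtz component. The latter is eliminated at the boundary, and a transport equation is derived for the energy of the former, glancing directions included. For clamped and simply supported edges, the geometric control condition is shown to give interior observability and exact controllability in any positive time, as well as exponential stabilization. The same holds for free edges with nonzero Poisson ratio if the control region also meets every geodesic of the free boundary, and an example shows that this hypothesis cannot be dropped. Finally, a clamped plate is shown to be observable from a single boundary trace, up to a finite-dimensional space of eigenmodes.
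\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Damping the bending vibrations of a thin plate, or bringing them to rest, by acting on a small part of the plate is a basic task in structural engineering and noise reduction \cite{Lagnese}. Mathematically, both tasks reduce to an observability inequality, which bounds the energy of a solution by a measurement made in the control region. For the wave equation, the regions that work are described by the rays of geometrical optics. This paper establishes a criterion of the same kind for plates under the three classical edge conditions.

The geometric control condition (GCC) requires that every ray, reflected at the boundary or gliding along it, reach the control region. Bardos, Lebeau, and Rauch \cite{BLR} proved that it implies observability for the wave equation. Lebeau \cite{Lebeau} showed that it gives observability in arbitrarily short time for the Schr\"odinger equation and for the plate equation with the conditions $w=\Delta w=0$. Under these conditions the plate operator is the square of the Dirichlet Laplacian, so second-order theory applies. The same structure underlies the results of \cite{Jaffard,Burq}, which go beyond the GCC in special geometries.

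Much less is known when the edge is clamped, free, or simply supported with a physical Poisson ratio. The results on exact controllability and exponential decay that we know of rest on multipliers. They typically require the control to act on or near the whole set of boundary points where $x-x_0$ points outward, for some fixed $x_0$; see \cite{Lions,LT,Lagnese,Tebou} and the review in \cite[Section 1.1]{LZ}. With no geometric assumption, logarithmic decay was proved by Le Rousseau and Robbiano \cite{LR} for clamped plates and by Le Rousseau and Zongo \cite{LZ} for general boundary conditions. To our knowledge, it has remained open whether the GCC suffices, even for a clamped plate. A simple test case is a disk controlled from a thin neighborhood of one radius. This region satisfies the GCC but contains only a short arc of the boundary.

Our starting point is the idea used by Dong and Li \cite{DL} for inverse scattering by a clamped cavity. They split a biharmonic wave into solutions of the Helmholtz and modified Helmholtz equations. Only the first component propagates, and the second contributes nothing to the boundary terms of their reciprocity identities. We apply this splitting to high-frequency wave packets in a bounded plate. Eliminating the second component leaves a Robin-type condition with a real symbol for the first. A single function, built from this symbol, then gives the boundary term in Green's formula. It is positive on all propagating and glancing directions, and it vanishes only at the flexural edge wave of Konenkov \cite{Konenkov}.

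Several other ingredients are borrowed. The reflection of high-frequency plate waves away from glancing is described in \cite{SV,BH}, and a recent comparison between clamped plates and membranes at high frequency is given in \cite{KLM}. The use of defect measures at a boundary follows \cite{GL,BL}. That a transport equation forces a measure to be carried by rays is shown in \cite{BL,BDL}. We give a short proof of the version needed here, using the superposition principle \cite{AGS} and the description of rays as elastic bounces \cite{Schatzman}. The passage from wave packets to the time domain is adapted from \cite{BLR,BZ,RTTT}.

The paper makes two main contributions:

\begin{enumerate}
\item A transport equation, valid up to glancing directions, for the energy of high-frequency plate waves under clamped, simply supported, and free conditions (Theorem \ref{transport}).

\item Interior and boundary observability in any positive time under the GCC (Theorems \ref{interior} and \ref{boundary}), with an additional condition on free edges that cannot be omitted (Theorem \ref{sharp}).
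\end{enumerate}

Section \ref{S2} formulates the problem and introduces the decomposition. Section \ref{S3} derives the boundary relations and the transport equation. Section \ref{S4} proves the observability results, and Section \ref{S5} contains concluding remarks.

\section{Problem formulation}\label{S2}

Let $\Omega\subset\R^d$, $d\geq2$, be a bounded connected open set with $C^\infty$ boundary $\Gamma$ and \emph{inward} unit normal $n$. Write $\Gamma$ as a disjoint union $\Gamma_c\cup\Gamma_s\cup\Gamma_f$, where each part is a possibly empty union of components. The Poisson ratio $\sigma$ is assumed to satisfy
\[
-\frac1{d-1}<\sigma<1,\qquad \sigma\neq0\ \text{ if }\ \Gamma_f\neq\emptyset.
\]
The displacement $w$ solves the plate equation
\begin{equation}\label{plate}
\partial_t^2w+\Delta^2w=0\quad\text{in }\R\times\Omega
\end{equation}
with the clamped, simply supported, and free conditions
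\begin{equation}\label{bc}
w=\partial_nw=0\ \text{ on }\Gamma_c,\qquad w=Mw=0\ \text{ on }\Gamma_s,\qquad Mw=Nw=0\ \text{ on }\Gamma_f.
\end{equation}
Here
\[
Mw=\sigma\Delta w+(1-\sigma)(D^2w\,n)\cdot n,\qquad
Nw=\partial_n\Delta w+(1-\sigma)\operatorname{div}_\Gamma(D^2w\,n)_\Gamma,
\]
and the subscript $\Gamma$ on a vector denotes its tangential part.

Let $V$ be the space of $u\in H^2(\Omega)$ with $u=0$ on $\Gamma_c\cup\Gamma_s$ and $\partial_nu=0$ on $\Gamma_c$. The form
\[
\mathfrak a(u)=\int_\Omega\big\{\sigma|\Delta u|^2+(1-\sigma)|D^2u|^2\big\}\dd x,\qquad u\in V,
\]
controls $\|D^2u\|^2$. It defines a nonnegative self-adjoint operator $A$ in $L^2(\Omega)$, which is $\Delta^2$ with the conditions \eqref{bc}. Let $\varphi_k$ be an orthonormal basis with $A\varphi_k=\kappa_k^4\varphi_k$, $\kappa_k\geq0$. The kernel of $A$ consists of affine functions. Elliptic regularity gives
\begin{equation}\label{reg}
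\|u\|_{H^{4j}(\Omega)}\leq C_j\big(\|A^ju\|+\|u\|\big),\qquad u\in D(A^j).
\end{equation}
The energy $\mathcal E(w)=\mathfrak a(w)+\|\partial_tw\|^2$ is conserved. It is the squared norm of $(w,\partial_tw)$ in the state space $X=(V/\ker A)\times L^2(\Omega)$.

A \emph{ray} is a unit speed generalized geodesic of $\overline\Omega$ in the sense of Melrose and Sj\"ostrand \cite[Definition 24.3.7]{Hormander}. It is straight inside $\Omega$, and it is reflected specularly at transversal contacts with $\Gamma$, which are isolated. It is also straight through tangential contacts at which $\Gamma$ curves strictly away from it. At every other tangential contact, it has the acceleration of a geodesic of $\Gamma$. Rays need not be determined by their initial data, and we make no assumption on the order of contact. As in \cite{BLR}, a contact is \emph{nondiffractive} if the straight line through the contact point, in the incoming direction, is not contained in $\overline\Omega$ near that point.

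Let $\omega\subset\overline\Omega$ and $\Gamma_0\subset\Gamma_c$ be relatively open sets, either of which may be empty. We consider two conditions:
\begin{itemize}
\item[(G1)] There is $\ell>0$ such that every ray of length $\ell$ meets $\omega$ or has a nondiffractive contact with $\Gamma_0$.
\item[(G2)] Every complete geodesic of $\Gamma_f$ meets $\omega$.
\end{itemize}
Condition (G1) is the GCC. Condition (G2) is void if $\Gamma_f=\emptyset$. For $d=2$, it says that $\omega$ meets each free boundary curve.

Define the space of wave packets
\[
\mathcal W(\kappa,\varepsilon)=\operatorname{span}\{\varphi_k:|\kappa_k-\kappa|\leq\varepsilon\}.
\]
A \emph{packet sequence} is a sequence $u\in\mathcal W(\kappa,\varepsilon)$ with $\|u\|=1$, $h=1/\kappa\to0$, and $\varepsilon\to0$. The index of the sequence is suppressed. As in \cite{DL}, set
\begin{equation}\label{split}
\uH=\tfrac12(1-h^2\Delta)u,\qquad \uM=\tfrac12(1+h^2\Delta)u.
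\end{equation}
Then $u=\uH+\uM$ and $h^2\Delta u=\uM-\uH$. With $g=\frac12(h^4A-1)u$, we have
\begin{equation}\label{HM}
(-h^2\Delta-1)\uH=g,\qquad(-h^2\Delta+1)\uM=-g\quad\text{in }\Omega.
\end{equation}

Let $H_h^j$ be the Sobolev space in which each derivative carries a factor $h$. For functions on $\Omega$ or $\Gamma$, the notation $f=O(h^a)$ means that $h^{-a}f$ is bounded in \emph{every} $H^j_h$, and $f=o(h^a)$ means that it tends to zero in every $H_h^j$. By interpolation, if $f=O(h^a)$ and $h^{-a}f\to0$ in $L^2$, then $f=o(h^a)$. Taking a trace costs a factor $h^{-1/2}$. Since $g\in\mathcal W(\kappa,\varepsilon)$ and $\|g\|\leq C\varepsilon h$, it follows from \eqref{reg} that
\[
u,\ \uH,\ \uM=O(1),\qquad g=o(h).
\]

Near $\Gamma$ we use the coordinates $x=y+rn(y)$, in which
\[
\Delta=\partial_r^2+J\partial_r+\Delta_r.
\]
Here $J$ is smooth and $\Delta_r$ is the Laplacian of the parallel surface. We write
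\[
f'=h\partial_rf,\qquad L=-h^2\Delta_\Gamma,
\]
and identify $\eta\in T_y^*\Gamma$ with a tangent vector.

We use the standard semiclassical calculus \cite[Chapters 4, 5, 14]{Zworski}. Let $\Psi$ be the class of semiclassical pseudodifferential operators on $\Gamma$ of finite order whose symbols have expansions in powers of $h$. These operators preserve the classes $O(h^a)$ and $o(h^a)$, and their commutators lie in $h\Psi$. If $F(s)$ is a symbol on $[0,\infty)$, then $F(L)\in\Psi$ has principal symbol $F(|\eta|^2)$. The letter $E$ denotes an element of $\Psi$ that may change from line to line. Finally, a bounded sequence $f$ in $L^2(\R^d)$ or $L^2(\Gamma)$ has a subsequence with a \emph{defect measure}. This is a finite nonnegative measure $\mu$ such that $\langle\Op(c)f,f\rangle\to\int c\dd\mu$ for all compactly supported smooth symbols $c$.

\section{Boundary relations and transport of energy}\label{S3}

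Throughout this section, $u$ is a packet sequence. A \emph{cutoff} is a real function $\chi\in C^\infty([0,\infty))$ that is constant near infinity.

The first lemma is the usual relation between the Cauchy data of an evanescent wave. The form of its remainder is needed for edge waves.

\begin{lemma}\label{elliptic}
Suppose that $f=O(1)$ and $(-h^2\Delta\pm1)f=o(h)$ in $\Omega$. Let $\chi$ be a cutoff supported in $\{s\pm1>0\}$. Then
\[
\chi(L)\big(f'+(L\pm1)^{1/2}f\big)=hEf+o(h^{1/2})\quad\text{on }\Gamma.
\]
In particular, the left-hand side is $O(h^{1/2})$.
\end{lemma}

\begin{proof}
Fix $s_0<\min\supp\chi$ with $s_0\pm1>0$. For small $r_0$, choose a real tangential symbol $p(r,y,\eta)\geq c(1+|\eta|)$ of order one such that $p^2=|\eta|_r^2\pm1$ on the set $\mathcal O=\{r<r_0,\ |\eta|^2>s_0\}$. For $\Lambda=\Op(p+hp_1)$ and $Q=-h\partial_r+\Lambda-hJ$, we have
\[
Q(h\partial_r+\Lambda)=-(h\partial_r)^2-hJ\,h\partial_r+\Lambda^2-h(\partial_r\Lambda)-hJ\Lambda.
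\]
On $\mathcal O$, the symbol of the difference between this operator and $-h^2\Delta\pm1$ has no term of order $h^0$. Its term of order $h$ is $2pp_1$ plus a known symbol. Choose $p_1$ so that this term vanishes on $\mathcal O$.

Let $\mathcal G$ be the class of tangential operators of finite order that vanish near $r=r_0$ and are microsupported in $\{|\eta|^2\geq s_1\}$ for some $s_1>s_0$. The function $v=(h\partial_r+\Lambda)f$ is $O(1)$, and $GQv=o(h)$ for $G\in\mathcal G$. Hence
\begin{equation}\label{comm}
QGv=o(h)+h\widetilde Gv,\qquad\widetilde G\in\mathcal G.
\end{equation}
If $\phi$ vanishes near $r=r_0$, integration by parts and G\aa rding's inequality give $\operatorname{Re}\langle Q\phi,\phi\rangle\geq\frac h2\|\phi\|_{L^2(\Gamma)}^2+c\|\phi\|^2$, where the interior norm is that of $L^2(\mathrm{d}r\,\mathrm{d}S(y))$. Therefore
\[
h^{1/2}\|\phi\|_{L^2(\Gamma)}+\|\phi\|\leq C\|Q\phi\|.
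\]
Applying this to \eqref{comm} gives $\|Gv\|=O(h)$ for all $G\in\mathcal G$. The right-hand side of \eqref{comm} is then $o(h)$ in $L^2$, and a second application gives $\|Gv\|_{L^2(\Gamma)}=o(h^{1/2})$. Take $G=(1+L)^j\chi(L)$ near $r=0$, and note that $\chi(L)\Lambda=\chi(L)(L\pm1)^{1/2}-hE$ at $r=0$.
\end{proof}

We now eliminate the modified Helmholtz component. Put $q(s)=(1-\sigma)s$ and $K=(1-q)/(1+q)$. Define functions $\alpha(s)$, $\beta(s)$ and a boundary function $z=O(h^{-1/2})$ by
\[
\begin{array}{llll}
\text{on }\Gamma_c:\quad&\alpha=1,\quad&\beta=(1+s)^{1/2},&z=\uH;\\[2pt]
\text{on }\Gamma_s:&\alpha=0,&\beta=1,&z=-\uH';\\[2pt]
\text{on }\Gamma_f:&\alpha=1,&\beta=(1+s)^{1/2}K(s)^2,\quad&z=\uH.
\end{array}
\]

\begin{lemma}\label{robin}
On $\Gamma$, we have
\begin{equation}\label{cauchy}
\uH=\alpha(L)z+O(h^{1/2}),\quad \uH'=-\beta(L)z+O(h^{1/2}),\quad \uM=Ez+O(h^{1/2}).
\end{equation}
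On $\Gamma_f$, more precisely,
\begin{equation}\label{cauchy2}
\uH'=-\beta(L)z+hEz+o(h^{1/2}).
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{elliptic} with the plus sign and $\chi=1$ gives
\begin{equation}\label{dtn}
\uM'=-(1+L)^{1/2}\uM+hE\uM+o(h^{1/2})\quad\text{on }\Gamma.
\end{equation}
On $\Gamma_c$ we have $\uM=-\uH$ and $\uM'=-\uH'$, so \eqref{cauchy} follows from \eqref{dtn}.

For the other two parts, note that $Mu=\Delta u-(1-\sigma)(\Delta_\Gamma u+J\partial_ru)$ and $(D^2u\,n)_\Gamma=\nabla_\Gamma\partial_nu-(Dn)\nabla_\Gamma u$. By \eqref{split},
\begin{equation}\label{MN}
\begin{aligned}
h^2Mu&=(q(L)-1)\uH+(q(L)+1)\uM-h(1-\sigma)Ju',\\
h^3Nu&=(1-q(L))\uM'-(1+q(L))\uH'+hEu.
\end{aligned}
\end{equation}
On $\Gamma_s$ we have $\uM=-\uH$. The first identity then gives $\uH=O(h^{1/2})$, which proves \eqref{cauchy} there.

On $\Gamma_f$, both lines of \eqref{MN} vanish. Since $1+q(L)$ has an inverse in $\Psi$,
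\[
\uM=K(L)\uH+hEu',\qquad\uH'=K(L)\uM'+hEu.
\]
Together with \eqref{dtn}, this proves \eqref{cauchy}. It also shows that each of the four traces $\uH,\uH',\uM,\uM'$ has the form $Ez+O(h^{1/2})$. Substituting this into the terms that carry a factor $h$ gives \eqref{cauchy2}.
\end{proof}

The function that governs the rest of the analysis is
\[
e(s)=\beta(s)^2+(1-s)\alpha(s)^2.
\]
We have $e=2$ on $\Gamma_c$ and $e=1$ on $\Gamma_s$. On $\Gamma_f$, writing $\vartheta=1-\sigma\in(0,2)$,
\begin{equation}\label{poly}
(1+\vartheta s)^4e(s)=2\big\{1+(6\vartheta^2-4\vartheta)s^2+(\vartheta^4-4\vartheta^3)s^4\big\}.
\end{equation}
The right-hand side is a quadratic polynomial in $s^2$ with positive constant term and negative leading coefficient. At $s=1$ it equals $2\sigma^4>0$. Thus, on $\Gamma_f$, the rational function $e$ has exactly one zero $s_*$ in $[0,\infty)$, this zero is simple, and $s_*>1$. Moreover, $e$ has a nonzero limit at infinity. In all three cases, $e>0$ on $[0,1]$.

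The next result is Green's formula for the Helmholtz component. Let $b(x,\xi)$ be a real polynomial in $\xi$ with coefficients in $C_c^\infty(\R^d)$, and let $B=b(x,hD)$. Polynomial division in $\zeta$ defines $b_0$ and $b_1$ on $T^*\Gamma$ by
\begin{equation}\label{division}
b(y,\eta+\zeta n)\equiv b_0(y,\eta)+b_1(y,\eta)\zeta\pmod{\zeta^2+|\eta|^2-1}.
\end{equation}
Let $B_0$ and $B_1$ be semiclassical differential operators on $\Gamma$ with these principal symbols.

\begin{lemma}\label{green}
The quantity
\[
\frac{\ii}{h}\big\langle[-h^2\Delta,B]\uH,\uH\big\rangle_\Omega+\big\langle B_1e(L)z,z\big\rangle_\Gamma
\]
is bounded. It tends to zero if
\begin{equation}\label{small}
z=o(h^{-1/2})\quad\text{on }\Gamma.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathsf D=-\ii h\partial_r$. By \eqref{HM}, the estimate $g=o(h)$, and Green's second identity,
\begin{equation}\label{green2}
\frac{\ii}{h}\big\langle[-h^2\Delta,B]\uH,\uH\big\rangle_\Omega
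=-\langle\mathsf DB\uH,\uH\rangle_\Gamma-\langle B\uH,\mathsf D\uH\rangle_\Gamma+o(1).
\end{equation}
Using the equation for $\uH$ to remove higher normal derivatives, we obtain on $\Gamma$
\[
B\uH=B_0\uH+B_1\mathsf D\uH+hR_1,\qquad
\mathsf DB\uH=B_0\mathsf D\uH+B_1(1-L)\uH+hR_2.
\]
Here $R_1$ and $R_2$ are sums of traces of semiclassical derivatives of $\uH$ and of $h^{-1}g$. All such traces are $O(h^{-1/2})$. Under \eqref{small} they are $o(h^{-1/2})$, by \eqref{cauchy} and the equation.

By \eqref{cauchy}, we may replace $\uH$ by $\alpha(L)z$ and $\mathsf D\uH$ by $\ii\beta(L)z$. Each error made so far in \eqref{green2} is a pairing of an $O(h^{1/2})$ function with one of the above traces. It is therefore bounded, and it tends to zero under \eqref{small}. Up to such errors, the sum of the two boundary pairings in \eqref{green2} is
\[
\ii\big\langle(\alpha B_0\beta-\beta B_0\alpha)z,z\big\rangle_\Gamma
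+\big\langle(\alpha B_1(1-L)\alpha+\beta B_1\beta)z,z\big\rangle_\Gamma,
\]
where $\alpha=\alpha(L)$ and $\beta=\beta(L)$. The first operator lies in $h\Psi$. The second equals $B_1e(L)$ modulo $h\Psi$. Terms in $h\Psi$ give errors of the same kind as before.
\end{proof}

Fix a real $\psi\in C_c^\infty([0,\infty))$ such that $\psi=1$ near $[0,1]$ and $e>0$ on $\supp\psi$ in all three cases. Set
\[
z_1=(\psi\sqrt e)(L)z.
\]
The following lemma improves the trace bound, except at the frequency $s_*$.

\begin{lemma}\label{traces}
The following estimates hold.
\begin{enumerate}
\item[(i)] $(\chi e)(L)z=O(h^{1/2})$ for every cutoff $\chi$ supported in $(1,\infty)$.
\item[(ii)] $z_1=O(1)$.
\item[(iii)] $z=O(1)$ on $\Gamma_c\cup\Gamma_s$. On $\Gamma_f$, we have $\chi(L)z=O(1)$ for every cutoff $\chi$ that vanishes near $s_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{elliptic} with the minus sign and \eqref{cauchy} show that the function $\chi\cdot(\beta-\alpha\sqrt{s-1})$ of $L$ maps $z$ to $O(h^{1/2})$. Since
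\[
e=(\beta+\alpha\sqrt{s-1})(\beta-\alpha\sqrt{s-1})\qquad\text{for }s>1,
\]
this proves (i).

Extend $n$ to a vector field in $C_c^\infty(\R^d)$, and apply Lemma \ref{green} with $b=n(x)\cdot\xi$. Then $b_1=1$, and $h^{-1}[-h^2\Delta,B]$ is a semiclassical differential operator. Hence $\langle e(L)z,z\rangle_\Gamma$ is bounded. By (i), so is
\[
\|z_1\|_{L^2(\Gamma)}^2=\langle e(L)z,z\rangle_\Gamma-\big\langle((1-\psi^2)e)(L)z,z\big\rangle_\Gamma.
\]
As $\psi$ has compact support, (ii) follows.

For (iii), take $\chi=1$ on $\Gamma_c\cup\Gamma_s$. In every case $\chi/e$ is a symbol, and
\[
\chi(L)z=(\chi\psi/\sqrt e)(L)z_1+(\chi/e)(L)\,((1-\psi^2)e)(L)z.
\]
The claim follows from (i) and (ii).
\end{proof}

The part of $z$ at the frequency $s_*$ represents edge waves. They travel along the geodesics of $\Gamma_f$, so they are detected under (G2).

\begin{lemma}\label{edge}
If {\rm(G2)} holds and $\|u\|_{L^2(\omega)}\to0$, then \eqref{small} holds.
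\end{lemma}

\begin{proof}
By Lemma \ref{traces}, it suffices to consider $\Gamma_f$. Let $\tilde z=h^{1/2}z=O(1)$, and let $\nu_*$ be a defect measure of $\tilde z$ along any subsequence. Its total mass is $\lim\|\tilde z\|^2$, because $\tilde z$ is bounded in $H^1_h$. By Lemma \ref{traces}(iii), it is supported in $\Sigma=\{|\eta|^2=s_*\}$. We show that $\nu_*=0$.

Let $\theta\in C^\infty(\overline\Omega)$ be supported in $\omega$. Interpolation gives $\theta u=o(1)$. Since $\theta$ is arbitrary, also $\theta\uH=o(1)$, and so $\theta\tilde z=o(1)$. Thus $\nu_*$ vanishes over $\omega\cap\Gamma_f$.

Take $\chi\in C_c^\infty((1,\infty))$ equal to one near $s_*$, and put $F=\chi\cdot(\sqrt{s-1}-\beta)$. Lemma \ref{elliptic} and \eqref{cauchy2} yield
\[
F(L)\tilde z=hE\tilde z+o(h).
\]
Let $E_0$ be the principal symbol of this $E$. For $c\in C_c^\infty(T^*\Gamma_f)$, self-adjointness of $F(L)$ gives
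\[
\frac\ii h\big\langle[F(L),\Op(c)]\tilde z,\tilde z\big\rangle
=\ii\langle\Op(c)\tilde z,E\tilde z\rangle-\ii\langle\Op(c)E\tilde z,\tilde z\rangle+o(1).
\]
In the limit we obtain
\[
\int_\Sigma\Big(\frac{\mathrm dF}{\mathrm ds}(s_*)\,\{|\eta|^2,c\}-2c\operatorname{Im}E_0\Big)\dd\nu_*=0.
\]
The derivative of $F$ at $s_*$ is nonzero, because $s_*$ is a simple zero of $e$. Hence $\nu_*$ solves a linear transport equation along the geodesic flow on $\Sigma$, with a smooth coefficient of order zero. The flow therefore carries $\nu_*$ to a smooth positive multiple of itself, and $\supp\nu_*$ is invariant. By (G2), this support is empty.
\end{proof}

We can now describe the transport of energy. Let $\mathbb S$ be the unit sphere and $\mathbb B$ the closed unit ball in $\R^d$.

\begin{theorem}\label{transport}
Suppose that \eqref{small} holds. Along a subsequence, $1_\Omega\uH$ has a defect measure $\mu$ that is a probability measure on $\overline\Omega\times\mathbb S$. There is a finite nonnegative measure $m$ on $\Gamma\times\mathbb B$ such that
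\begin{equation}\label{teq}
\int\xi\cdot\nabla_xb\dd\mu+\int n(x)\cdot\nabla_\xi b\dd m=0,\qquad b\in C^1(\R^{2d}).
\end{equation}
If $\|u\|_{L^2(\omega)}\to0$, then $\mu(\omega\times\mathbb S)=0$. If $h^2\|\Delta u\|_{L^2(\Gamma_0)}\to0$, then $m(\Gamma_0\times\mathbb B)=0$.
\end{theorem}

\begin{proof}
By \eqref{cauchy} and \eqref{small}, the trace of $\uM$ is $o(h^{-1/2})$. Integrating the second equation of \eqref{HM} against $\overline{\uM}$ gives
\[
\|h\nabla\uM\|^2+\|\uM\|^2=-\langle g,\uM\rangle_\Omega-h\langle\uM',\uM\rangle_\Gamma\to0.
\]
In particular, $\|\uH\|\to1$.

Let $U=1_\Omega\uH$. For $f\in C^\infty(\overline\Omega)$, we have
\[
h\partial_j(1_\Omega f)=1_\Omega h\partial_jf+hn_jf\delta_\Gamma,\qquad
\|hn_jf\delta_\Gamma\|_{H_h^{-1}}\leq Ch^{1/2}\|f\|_{L^2(\Gamma)}.
\]
All semiclassical derivatives of $\uH$ have traces $o(h^{-1/2})$. By induction, if $B$ is a semiclassical differential operator of order $j$, then
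\begin{equation}\label{zeroext}
BU-1_\Omega B\uH\to0\quad\text{in }H_h^{-j}(\R^d).
\end{equation}
In particular, $(-h^2\Delta-1)U\to0$ in $H_h^{-2}$. Hence $U-\theta(hD)U\to0$ in $L^2$ whenever $\theta\in C_c^\infty(\R^d)$ equals one near $\mathbb S$. It follows that a defect measure $\mu$ of $U$ is a probability measure on $\overline\Omega\times\mathbb S$. Pairing \eqref{zeroext} with $\theta(hD)U$ also gives
\begin{equation}\label{moments}
\langle b(x,hD)\uH,\uH\rangle_\Omega\to\int b\dd\mu
\end{equation}
for every $b$ that is polynomial in $\xi$.

Pass to a further subsequence so that $z_1$ has a defect measure $\nu$. By Lemma \ref{traces}(i), it is supported in $\{|\eta|\leq1\}$. The same lemma and \eqref{small} give
\[
\langle B_1e(L)z,z\rangle_\Gamma=\langle B_1z_1,z_1\rangle_\Gamma+o(1)\to\int b_1\dd\nu.
\]
The principal symbol of $\frac\ii h[-h^2\Delta,B]$ is $2\xi\cdot\nabla_xb$. Lemma \ref{green} and \eqref{moments} therefore yield
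\begin{equation}\label{teq0}
2\int\xi\cdot\nabla_xb\dd\mu+\int b_1\dd\nu=0.
\end{equation}
For $|\eta|\leq1$, put $\zeta=(1-|\eta|^2)^{1/2}$. Evaluating \eqref{division} at $\pm\zeta$, and using continuity at $\zeta=0$, we find
\[
b_1(y,\eta)=\frac12\int_{-1}^1n\cdot\nabla_\xi b(y,\eta+\tau\zeta n)\dd\tau.
\]
Let $m$ be the image of $\frac14\,\nu\otimes\mathrm d\tau$ under the map $(y,\eta,\tau)\mapsto(y,\eta+\tau\zeta n)$. Then \eqref{teq0} becomes \eqref{teq} for polynomial $b$. The general case follows by approximation in $C^1$ on compact sets.

The assertion about $\omega$ holds because $u-\uH\to0$ in $L^2$. On $\Gamma_c$, we have $h^2\Delta u=-2z$ and $z=O(1)$. If $z\to0$ in $L^2(\Gamma_0)$, then pseudolocality shows that $\nu$ vanishes over $\Gamma_0$, and so does $m$.
\end{proof}

\section{Observability}\label{S4}

This section proves the main results. The first two lemmas show that a solution of \eqref{teq} produces arbitrarily long rays.

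\begin{lemma}\label{bounce}
Let $\gamma$ be a Lipschitz curve in $\overline\Omega$, defined on an open interval, with $|\dot\gamma|=1$ almost everywhere. Suppose that $\ddot\gamma=n(\gamma)\lambda$ in the sense of distributions, where $\lambda$ is a finite nonnegative measure carried by $\{t:\gamma(t)\in\Gamma\setminus\Gamma_0\}$. Then $\gamma$ is a ray with no nondiffractive contact with $\Gamma_0$.
\end{lemma}

\begin{proof}
The curve is straight near every time at which it lies in $\Omega$ or in $\Gamma_0$. This gives the last assertion.

Near a contact time $t_0$, let $r(t)$ be the distance from $\gamma(t)$ to $\Gamma$. The velocity has bounded variation. Write it as $\dot\gamma=\eta+\zeta\nabla r$ with $\eta\perp\nabla r$, and put $k=(D^2r\,\eta)\cdot\eta$. Since $D^2r\,\nabla r=0$,
\[
\dot r=\zeta,\qquad\dot\zeta=k+\lambda,\qquad\dot\eta=-k\nabla r-\zeta D^2r\,\eta.
\]
Thus $\eta$, $k$, and $\zeta^2=1-|\eta|^2$ are Lipschitz, and $\frac{\mathrm d}{\mathrm dt}\zeta^2=2k\zeta$.

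If $\zeta^2(t_0)>0$, the constraint $r\geq0$ forces $\zeta(t_0-)<0<\zeta(t_0+)$. This is an isolated specular reflection. If $\zeta(t_0)=0$, then $\zeta$ is continuous at $t_0$, and there are three cases.

If $k(t_0)>0$, then $r$ is strictly convex near $t_0$. The contact is isolated and $\lambda$ has no atom at $t_0$, so $\gamma$ is straight near $t_0$.

If $k(t_0)=0$, then $|\zeta(t)|\leq\big|\int_{t_0}^t|k|\big|=o(|t-t_0|)$.

If $k(t_0)<0$, the function $I=\frac12\zeta^2-kr$ satisfies $|\dot I|=|\dot kr|\leq CI$ near $t_0$, and $I(t_0)=0$. Hence $r$ and $\zeta$ vanish near $t_0$.

In the last two cases, $\dot\gamma$ is differentiable at $t_0$ with derivative $-k(t_0)n$. This is the acceleration of a geodesic of $\Gamma$, so $\gamma$ is a ray.
\end{proof}

We use the superposition principle \cite[Theorem 8.2.1]{AGS} in the following stationary form. Let $\pi$ be a probability measure on a Euclidean space, and let $v$ be a bounded Borel vector field with $\operatorname{div}(v\pi)=0$. Then, for each $S>0$, there is a probability measure on the absolutely continuous solutions of $\dot Y=v(Y)$ on $[0,S]$ under which $Y(\tau)$ has law $\pi$ for every $\tau$.

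\begin{lemma}\label{super}
Let $\mu$ be a probability measure on $K_1=(\overline\Omega\setminus\omega)\times\mathbb S$, and let $m$ be a finite nonnegative measure on $K_2=(\Gamma\setminus\Gamma_0)\times\mathbb B$. If \eqref{teq} holds, then {\rm(G1)} fails.
\end{lemma}

\begin{proof}
Choose a Borel density $\rho=\mathrm d\mu/\mathrm d(\mu+m)$ with values in $[0,1]$, such that $\rho=0$ off $K_1$ and $\rho=1$ on $K_1\setminus K_2$. Extend $n$ to a field in $C_c^\infty(\R^d)$. Put $v=(\rho\xi,(1-\rho)n(x))$ on $K_1\cup K_2$ and $v=0$ elsewhere. Equation \eqref{teq} states that $\operatorname{div}(v(\mu+m))=0$.

By the superposition principle and Fubini's theorem, for each $S$ there is a Lipschitz curve $(x(\tau),\xi(\tau))$, $0\leq\tau\leq S$, in the compact set $K_1\cup K_2$ with
\[
\frac{\mathrm dx}{\mathrm d\tau}=\rho\xi,\qquad\frac{\mathrm d\xi}{\mathrm d\tau}=(1-\rho)n(x)\quad\text{almost everywhere}.
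\]
Let $t(\tau)=\int_0^\tau\rho$. Since $x\in\Gamma$ wherever $\rho<1$,
\[
\frac{\mathrm d}{\mathrm d\tau}\big(\xi\cdot n(x)\big)=\rho\,\xi\cdot(Dn)\xi+1-\rho.
\]
Integration gives $S-t(S)\leq C(1+t(S))$. Hence $t(S)$ is as large as we wish.

Define the Lipschitz curve $\gamma$ by $\gamma(t(\tau))=x(\tau)$. The image of $\rho\dd\tau$ under $t(\cdot)$ is Lebesgue measure. Thus, for almost every $t$, we have $(\gamma(t),\dot\gamma(t))=(x(\tau),\xi(\tau))\in K_1$ for some $\tau$ with $t(\tau)=t$. It follows that $\gamma$ has unit speed and, by continuity, never meets $\omega$. Let $\lambda$ be the image of $(1-\rho)\dd\tau$ under $t(\cdot)$. It is carried by $\{\gamma\in\Gamma\setminus\Gamma_0\}$. For $f\in C_c^\infty((0,t(S)))$,
\[
\int\dot\gamma\dot f\dd t=\int\xi\,\frac{\mathrm d}{\mathrm d\tau}f(t(\tau))\dd\tau=-\int f\,n(\gamma)\dd\lambda.
\]
By Lemma \ref{bounce}, $\gamma$ is an arbitrarily long ray that violates (G1).
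\end{proof}

Combining these lemmas with Section \ref{S3}, we obtain the observability of wave packets.

\begin{theorem}\label{packets}
Assume {\rm(G1)} and {\rm(G2)}. There are constants $\varepsilon,\kappa_*,C>0$ such that, for all $\kappa\geq\kappa_*$ and $u\in\mathcal W(\kappa,\varepsilon)$,
\begin{equation}\label{twosided}
C^{-1}\|u\|\leq\|u\|_{L^2(\omega)}+\kappa^{-2}\|\Delta u\|_{L^2(\Gamma_0)}\leq C\|u\|.
\end{equation}
\end{theorem}

\begin{proof}
If the upper bound fails for all choices of the constants, there is a packet sequence for which $h^2\Delta u=-2z$ is unbounded in $L^2(\Gamma_c)$. This contradicts Lemma \ref{traces}(iii).

If the lower bound fails, there is a packet sequence for which the middle expression tends to zero. Lemma \ref{edge} gives \eqref{small}. Theorem \ref{transport} then provides measures that satisfy the hypotheses of Lemma \ref{super}, which contradicts (G1).
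\end{proof}

Next we pass to the time domain. The solution group of \eqref{plate}--\eqref{bc} on $X$ is $\ee^{\ii t\mathcal A}$, where $\mathcal A$ is self-adjoint with compact resolvent. For $\kappa_k>0$, it has the eigenvalues $\pm\kappa_k^2$ with eigenvectors $(\varphi_k,\pm\ii\kappa_k^2\varphi_k)$. Its kernel is $\{0\}\times\ker A$. On finite sums of eigenvectors, define
\[
\mathcal C(w_0,w_1)=(w_1|_\omega,\Delta w_0|_{\Gamma_0})\in L^2(\omega)\times L^2(\Gamma_0).
\]
Let $\mathcal N$ be the span of all eigenvectors of $\mathcal A$ that are annihilated by $\mathcal C$.

\begin{lemma}\label{time}
Assume {\rm(G1)} and {\rm(G2)}, and let $T>0$. The map $Y\mapsto\mathcal C\ee^{\ii t\mathcal A}Y$ extends to a bounded map $\mathcal O_T$ from $X$ to $L^2(0,T;L^2(\omega)\times L^2(\Gamma_0))$. The space $\mathcal N$ is finite-dimensional, and
\[
\|Y\|\leq C_T\|\mathcal O_TY\|,\qquad Y\perp\mathcal N.
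\]
\end{lemma}

\begin{proof}
Suppose that $Y=(w_0,w_1)$ has spectrum in $[\tau-R,\tau+R]$, where $|\tau|$ is large compared with $R$. With $\kappa=|\tau|^{1/2}$, we have
\[
w_0\in\mathcal W(\kappa,R/\kappa),\qquad\|w_1-\ii\tau w_0\|\leq R\|w_0\|,\qquad
\kappa^2\|w_0\|\leq\|Y\|\leq2\kappa^2\|w_0\|.
\]
By \eqref{twosided}, there is $\delta>0$, independent of $R$, such that
\begin{equation}\label{window}
\delta\|Y\|\leq\|\mathcal CY\|\leq\delta^{-1}\|Y\|\qquad\text{if }|\tau|\geq\tau(R).
\end{equation}
Let $\Pi_j$ be the spectral projection of $\mathcal A$ onto $[j,j+1)$, $j\in\mathbb Z$. Each $\Pi_j$ has finite rank, so \eqref{window} implies that $\sup_j\|\mathcal C\Pi_j\|<\infty$. For a bounded and rapidly decreasing function $f$, put $f^*(\tau)=\sup_{0\leq a\leq1}|f(\tau-a)|$. Then
\[
\|\mathcal Cf(\tau-\mathcal A)Y\|\leq C\sum_jf^*(\tau-j)\|\Pi_jY\|.
\]
The Cauchy--Schwarz inequality gives
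\begin{equation}\label{schur}
\Big(\int_\R\|\mathcal Cf(\tau-\mathcal A)Y\|^2\dd\tau\Big)^{1/2}\leq C\sup_\tau\big\{(1+\tau^2)|f(\tau)|\big\}\,\|Y\|.
\end{equation}

For $\theta\in C_c^\infty(\R)$, the Fourier transform of $\theta(t)\mathcal C\ee^{\ii t\mathcal A}Y$ is $\mathcal C\hat\theta(\tau-\mathcal A)Y$. Taking $\theta=1$ on $[0,T]$, we see from \eqref{schur} that $\mathcal O_T$ is bounded.

Now fix a nonzero $\theta\in C_c^\infty((0,T))$ and write $\hat\theta=f_1+f_2$, where $f_1=1_{[-R,R]}\hat\theta$. If the spectrum of $Y$ lies in $\{|\tau|\geq\tau(R)+R\}$, then \eqref{window} gives
\[
\int_\R\|\mathcal Cf_1(\tau-\mathcal A)Y\|^2\dd\tau\geq\delta^2\|f_1\|_{L^2}^2\|Y\|^2.
\]
As $R\to\infty$, the norm of $f_1$ tends to $\|\hat\theta\|_{L^2}>0$, while the factor in \eqref{schur} for $f_2$ tends to zero. Fixing $R$ large, we obtain $\|Y\|\leq C\|\mathcal O_TY\|$ for such $Y$. Consequently, there is a spectral projection $\Pi$ of finite rank, depending on $T$, such that
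\begin{equation}\label{relaxed}
\|Y\|\leq C\big(\|\mathcal O_TY\|+\|\Pi Y\|\big),\qquad Y\in X.
\end{equation}

The rest is the compactness--uniqueness argument of \cite{BLR}. By \eqref{relaxed}, $\ker\mathcal O_T$ is finite-dimensional. Let $Y\in\ker\mathcal O_T$ and $T'<T$. For small $a>0$, the quotient $a^{-1}(\ee^{\ii a\mathcal A}Y-Y)$ lies in $\ker\mathcal O_{T'}$. By \eqref{relaxed} for $T'$, it converges in $X$ as $a\to0$. Hence $Y\in D(\mathcal A)$ and $\mathcal AY\in\ker\mathcal O_{T'}$ for every $T'<T$. Thus $\ker\mathcal O_T$ is invariant under $\mathcal A$, so it is spanned by eigenvectors and equals $\mathcal N$.

Finally, suppose that $Y_j\perp\mathcal N$ are unit vectors with $\mathcal O_TY_j\to0$. By \eqref{relaxed}, a subsequence converges to a unit vector in $\mathcal N\cap\mathcal N^\perp$, which is impossible.
\end{proof}

The first main result concerns observation and control from the interior.

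\begin{theorem}\label{interior}
Let $\omega\subset\overline\Omega$ be relatively open. Assume that every ray of some fixed length meets $\omega$, and that every complete geodesic of $\Gamma_f$ meets $\omega$. Then the following statements hold.
\begin{enumerate}
\item[(i)] For every $T>0$ there is $C_T$ such that all finite energy solutions of \eqref{plate}--\eqref{bc} satisfy
\begin{equation}\label{obs}
\mathcal E(w)\leq C_T\int_0^T\!\!\int_\omega|\partial_tw|^2\dd x\dd t.
\end{equation}
\item[(ii)] For every $T>0$, the equation $\partial_t^2w+\Delta^2w=1_\omega f$ with the conditions \eqref{bc} is exactly controllable in $X$ in time $T$, with controls $f\in L^2((0,T)\times\omega)$.
\item[(iii)] Let $a\in L^\infty(\Omega)$ be nonnegative and bounded below by a positive constant on $\omega$. There are $C,c>0$ such that all finite energy solutions of $\partial_t^2w+\Delta^2w+a\,\partial_tw=0$ with the conditions \eqref{bc} satisfy
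\[
\mathcal E(w)(t)\leq C\ee^{-ct}\mathcal E(w)(0),\qquad t\geq0.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma \ref{time} with $\Gamma_0=\emptyset$. The second component of an eigenvector of $\mathcal A$ is an eigenfunction of $A$. It is real analytic in the connected set $\Omega$, so it cannot vanish on $\omega$. Hence $\mathcal N=\{0\}$, which proves (i).

Inequality \eqref{obs} says that the adjoint of the map from controls to final states is bounded below. That map is therefore onto, which proves (ii).

For (iii) we follow \cite{Haraux}. Let $\tilde w$ be the undamped solution with the same data as $w$. Duhamel's formula bounds $\partial_t(w-\tilde w)$ by $a\,\partial_tw$ in $L^2((0,1)\times\Omega)$. By (i),
\[
\mathcal E(w)(0)\leq C\int_0^1\!\!\int_\Omega a|\partial_t\tilde w|^2\dd x\dd t
\leq C'\int_0^1\!\!\int_\Omega a|\partial_tw|^2\dd x\dd t.
\]
The last integral equals $\frac12\big(\mathcal E(w)(0)-\mathcal E(w)(1)\big)$. Thus the energy decreases by a fixed factor on each unit time interval.
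\end{proof}

The second main result concerns a clamped plate observed through the bending moment on part of its edge.

\begin{theorem}\label{boundary}
Let $\Gamma=\Gamma_c$. Assume that every ray of some fixed length has a nondiffractive contact with the open set $\Gamma_0\subset\Gamma$. Then the eigenfunctions $\varphi$ of $A$ with $\Delta\varphi=0$ on $\Gamma_0$ span a finite-dimensional space $\mathcal N_0$. For every $T>0$,
\begin{equation}\label{bobs}
\mathcal E(w)\leq C_T\int_0^T\!\!\int_{\Gamma_0}|\Delta w|^2\dd S\dd t
\end{equation}
for all finite energy solutions whose two initial data are $L^2$-orthogonal to $\mathcal N_0$. If $\Gamma$ is connected and real analytic, then $\mathcal N_0=\{0\}$.
\end{theorem}

\begin{proof}
The first two assertions are Lemma \ref{time} with $\omega=\emptyset$, since then $\mathcal N=\mathcal N_0\times\mathcal N_0$.

Suppose that $\Gamma$ is connected and analytic, that $A\varphi=\kappa^4\varphi$, and that $\Delta\varphi=0$ on $\Gamma_0$. The function $\varphi$ is analytic up to the boundary \cite{MN}, so $\Delta\varphi=0$ on all of $\Gamma$. The component $\varphi_{\rm M}$ defined by \eqref{split} then solves the modified Helmholtz equation with zero Dirichlet data, and so it vanishes. Hence $\varphi=\varphi_{\rm H}$ solves the Helmholtz equation with zero Cauchy data, and $\varphi=0$.
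\end{proof}

When $\mathcal N_0=\{0\}$, the duality method of \cite{Lions} turns \eqref{bobs} into exact controllability in $L^2(\Omega)\times H^{-2}(\Omega)$, in any positive time. The control is a single function $f\in L^2((0,T)\times\Gamma_0)$, acting through $w=0$ and $\partial_nw=1_{\Gamma_0}f$ on $\Gamma$.

Finally, we show that the GCC alone is not sufficient for a plate with a free hole.

\begin{theorem}\label{sharp}
Let $d=2$, and suppose that $\Gamma_f$ contains a circle $\{|x|=R\}$ that bounds a hole of $\Omega$. If $\overline\omega$ does not meet this circle, then \eqref{obs} fails for every $T>0$. In particular, it fails for $\omega=\overline\Omega\cap\{|x|>R+\delta\}$ with small $\delta>0$, although this set satisfies the GCC.
\end{theorem}

\begin{proof}
For $s$ near $s_*$ and a large integer $j$, put $\kappa=j/(R\sqrt s)$. In polar coordinates, consider
\[
u=\Big(c_1\frac{Y_j(\kappa|x|)}{Y_j(\kappa R)}+c_2\frac{K_j(\kappa|x|)}{K_j(\kappa R)}\Big)\ee^{\ii j\theta},
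\]
where $Y_j$ and $K_j$ are the Bessel and modified Bessel functions of the second kind. Then $\Delta^2u=\kappa^4u$, the two terms are $\uH$ and $\uM$, and $L$ acts on their traces as multiplication by $s$.

By Debye's expansions \cite[Sections 10.19 and 10.41]{NIST}, the logarithmic derivatives $\uH'/\uH$ and $\uM'/\uM$ on the circle tend to $-\sqrt{s-1}$ and $-\sqrt{s+1}$, uniformly for $s$ near $s_*$. By \eqref{MN}, the conditions $Mu=Nu=0$ form a real linear system for $(c_1,c_2)$ whose determinant tends uniformly to
\[
(1+q(s))^2\big(\beta(s)-\sqrt{s-1}\big).
\]
This function changes sign at $s_*$. Hence there are $s_j\to s_*$ for which the system has a solution with $|c_1|+|c_2|=1$.

Choose $\delta_0>0$ so small that $R+2\delta_0<R\sqrt{s_*}$ and the annulus $R<|x|\leq R+2\delta_0$ lies in $\Omega\setminus\overline\omega$. The same expansions show that $u$ and its derivatives are exponentially small in $j$ for $R+\delta_0\leq|x|\leq R+2\delta_0$. At distance $\varrho/\kappa$ from the circle, with $\varrho$ bounded, the radial factor of $u$ is
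\[
c_1\ee^{-\varrho\sqrt{s_*-1}}+c_2\ee^{-\varrho\sqrt{s_*+1}}+o(1).
\]
Cutting $u$ off between the radii $R+\delta_0$ and $R+2\delta_0$, we obtain $u_j\in D(A)$ such that
\[
u_j=0\ \text{ on }\omega,\qquad\|u_j\|\geq cj^{-1/2},\qquad\|(A-\kappa^4)u_j\|\leq C\ee^{-cj}.
\]
By Duhamel's formula, the solution with data $(u_j,\ii\kappa^2u_j)$ differs from $\ee^{\ii\kappa^2t}u_j$ by at most $CT\ee^{-cj}$ in $X$ for $0\leq t\leq T$. Its energy tends to infinity, while the right-hand side of \eqref{obs} tends to zero.

For the last assertion, a ray inside the annulus $R\leq|x|\leq R+\delta$ cannot glide along the circle and is reflected at most once. It therefore leaves the annulus within a bounded time.
\end{proof}

\section{Conclusion}\label{S5}

We have shown that the geometric control condition governs the plate equation under the classical edge conditions. The modified Helmholtz component is eliminated at the boundary, and the energy of the Helmholtz component is then transported along the rays of the wave equation. On a free edge, a second family of waves follows the geodesics of the boundary and has to be observed as well. The consequences are interior observability and controllability in any positive time, exponential stabilization, and boundary observability of clamped plates up to finitely many modes.

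Three matters are not settled here. We have excluded free edges with $\sigma=0$, for which \eqref{poly} shows that the edge wave merges with the glancing directions. We have assumed that the boundary is smooth, so corners are not covered. We have also not determined when the space $\mathcal N_0$ in Theorem \ref{boundary} is trivial for a general boundary. This is a separate unique continuation problem, studied for generic domains in \cite{OZ}.

\end{document}
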